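\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathsf T}
\newcommand{\Tt}{\widetilde{\mathsf T}}
\newcommand{\Bt}{\widetilde B}
\newcommand{\st}{\tilde\sigma}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Pp}{\mathcal P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Or}{\mathrm O}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Real trivectors in dimension ten]{Classification of real trivectors with simple singularities in dimension ten}
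\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the real trivectors in dimension 10 whose Pl\"ucker hyperplane section is smooth or has simple singularities. In dimension 9 the orbits are described by a Cartan subspace and a finite reflection group. In dimension 10 their place is taken by a cone of periods and an arithmetic group. We first obtain the classification over $\C$, together with the algebra of invariants, and then descend to $\R$ by Galois cohomology. The nonsingular real trivectors fall into 75 types, and their deformation classes correspond to chambers in hyperbolic spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A trivector of an $n$-dimensional vector space $V$ is an element of $\bigwedge^3V$, and to classify trivectors means to describe the orbits of $\GL(V)$ or $\SL(V)$ on this space. Over $\C$ the answer for $n\le8$ is due to Reichel, Schouten and Gurevich (see \cite[\S35]{Gur}), and for $n=9$ to Vinberg and Elashvili \cite{VE}. Over $\R$ the cases $n=7,8,9$ were settled by Westwick \cite{Wes}, by Djokovi\'c \cite{Dj}, and by Borovoi, de Graaf and L\^e \cite{BGL}. In these dimensions $\bigwedge^3V$ is a homogeneous component of a graded semisimple Lie algebra. For $n=10$ this is no longer so, and the $\SL(V)$-orbits depend on 21 parameters.

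Dimension ten has been studied in algebraic geometry. A nonzero trivector $\sigma$ of $\C^{10}$ defines a hyperplane section $X_\sigma$ of the Grassmannian $\Gr(3,10)$. Debarre and Voisin \cite{DV} found that a smooth $X_\sigma$ carries a Hodge structure of K3 type, and attached to $\sigma$ a hyperk\"ahler fourfold. Benedetti and Song \cite{BS} identified the integral Hodge structures of the two varieties. O'Grady \cite{OG} proved that a general $\sigma$ is determined up to $\GL(V)$ by this Hodge structure. Debarre, Han, O'Grady and Voisin \cite{DHOV} found four divisors of Hodge structures whose general members do not come from trivectors, and Oberdieck \cite{Ob} found a fifth.

We call $\sigma$ \emph{nonsingular} if $X_\sigma$ is smooth, and \emph{mild} if $X_\sigma$ has at most simple singularities, that is, isolated singularities of types $A$, $D$, $E$. All trivectors outside a subvariety of codimension 2 are mild. In the present paper we classify the mild trivectors in dimension ten, over $\R$ and over $\C$.

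For $n=9$ the closed orbits are the orbits of the little Weyl group on a Cartan subspace. For $n=10$ we use instead a lattice $\Lambda$ of signature $(20,2)$, a cone $\Cc\subset\Lambda\otimes\C$, and an arithmetic group $\Gamma$. We prove that they have the following properties.
\begin{itemize}
\item A mild trivector has a \emph{period vector} $z\in\Cc$, defined up to $\Gamma$, which determines its $\SL(10,\C)$-orbit. A vector occurs if and only if it is orthogonal to no $v\in\Lambda^*$ with $0<v^2<2$.
\item The singularities of $X_\sigma$ and the stabilizer of $\sigma$ can be read off from $z$.
\item The invariant polynomials on $\bigwedge^3\C^{10}$ are the automorphic forms on $\Cc$ with poles along the excluded hyperplanes. The discriminant is the square of a Borcherds product.
\end{itemize}

To pass to $\R$ we use Galois cohomology, as in \cite{BGL}. A real orbit is given by a period vector together with an involution of $\Lambda$. In dimension nine all real Cartan subspaces are conjugate \cite{BGL}. Their counterparts in dimension ten fall into 75 conjugacy classes.

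The main results are stated in Section \ref{s:results}. Section \ref{s:lattice} contains the facts about $\Lambda$ that we need. In Section \ref{s:periods} we construct the period vector and establish two identities by comparing degrees. In Section \ref{s:class} we classify the nonsingular complex orbits, the singular ones, and the real orbits, in this order.

The complex classification is the analogue of the theorem of Laza \cite{La} and Looijenga \cite{Lo9} on cubic fourfolds with simple singularities. The description of invariants by automorphic forms with poles follows the pattern of \cite{Lo3}. Those works rely on knowing the boundary of the GIT quotient, which is not available here. We use instead a bound on a class group and the positivity of the cuspidal divisor. Our treatment of real structures follows Nikulin \cite{Ni} and Finashin and Kharlamov \cite{FK}. In contrast with cubic fourfolds, the involution does not determine the deformation class even up to mirror image (Example \ref{ex}).

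We do not classify the trivectors that are not mild, in particular those in the null cone. The deformation classes are described by explicit hyperplane arrangements, but we count them for only one of the 75 types.

\subsection{Notation and conventions}
We write $V=\C^{10}$, $\T=\bigwedge^3V$ and $G=\SL(V)$. The Grassmannian $\Gr=\Gr(3,V^*)$ has dimension 21 and canonical bundle $\Oo(-10)$. We have $\T=H^0(\Gr,\Oo(1))$, and $X_\sigma$ is the zero scheme of $\sigma$. The set of nonsingular trivectors is $\T^\circ$, and $\mathcal R=\C[\T]^G$.

Root lattices are positive definite, $U$ is the hyperbolic plane, and $L^*$ is the dual of a lattice $L$. We write $v^2$ for $(v,v)$. A lattice is \emph{hyperbolic} if it is nondegenerate with exactly one negative square.

\section{The classification}\label{s:results}

Let $K$ be the lattice with Gram matrix $\left(\begin{smallmatrix}2&1\\1&6\end{smallmatrix}\right)$, and set
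\[\Lambda=K\oplus E_8^2\oplus U^2.\]
The group $\Lambda^*/\Lambda$ has order 11. Let $\Gamma$ be the group of isometries acting trivially on it, so that $\Or(\Lambda)=\Gamma\times\{\pm1\}$. A vector $v\in\Lambda^*$ is \emph{short} if $0<v^2<2$, and is a \emph{root} if $v^2=2$. Roots lie in $\Lambda$. Set
\begin{align*}
\Cc&=\{z\in\Lambda\otimes\C\mid (z,z)=0,\ (z,\bar z)<0\},\\
\Cc'&=\{z\in\Cc\mid z\text{ is orthogonal to no short vector}\}.
\end{align*}
The roots orthogonal to $z\in\Cc$ form a finite root system $R_z$. Its Weyl group $W_z$ is normal in the finite stabilizer $\Gamma_z$. We set $\Cc^\circ=\{z\in\Cc'\mid R_z=\emptyset\}$.

\subsection{The complex orbits}

\begin{theorem}\label{t:complex}
The period vector induces a bijection between the $\SL(10,\C)$-orbits of mild trivectors and $\Gamma\backslash\Cc'$. If $\sigma$ corresponds to $z$, then the orbit of $\sigma$ is closed and its stabilizer is isomorphic to $\Gamma_z/W_z$. The singular points of $X_\sigma$ correspond to the irreducible components of $R_z$ and have the same types.
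\end{theorem}

\begin{theorem}\label{t:inv}
The algebra $\mathcal R$ is isomorphic to $\bigoplus_{k\ge0}\mathcal A'_k$, where $\mathcal A'_k$ is the space of $\Gamma$-invariant holomorphic functions on $\Cc'$ that are homogeneous of degree $-k$. These functions are meromorphic on $\Cc$ and correspond to the invariants of degree $10k$.
\end{theorem}

\subsection{The real orbits}

\begin{theorem}\label{t:real}
The $\SL(10,\R)$-orbits of mild trivectors in $\bigwedge^3\R^{10}$ are in bijection with the $\Gamma$-orbits of triples $(z,\Pi,c)$, where $z\in\Cc'$, $\Pi$ is a basis of $R_z$, and $c\in\Gamma$ satisfies
\[c^2=1,\qquad cz=\bar z,\qquad c\Pi=\Pi.\]
The complex orbit containing such a real orbit is the one corresponding to $z$.
\end{theorem}

For a nonsingular real trivector, $\Pi$ is empty and $c$ is the action of complex conjugation on the vanishing cohomology of $X_\sigma$. We call the conjugacy class of $c$ the \emph{type} of $\sigma$. The eigenlattices $\Lambda_+$ and $\Lambda_-$ of $c$ are hyperbolic, and $\Lambda_-^*/\Lambda_-\cong(\Z/2\Z)^a$ for some $a$. Let $r$ be the rank of $\Lambda_-$. Put $\epsilon=0$ if $v^2\in\Z$ for all $v\in\Lambda_-^*$, and $\epsilon=1$ otherwise.

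\begin{table}[ht]
\caption{The types of nonsingular real trivectors}\label{tab}
\begin{tabular}{|r|l|l||r|l|l|}
\hline
$r$&$a$ for $\epsilon=1$&$a$ for $\epsilon=0$&$r$&$a$ for $\epsilon=1$&$a$ for $\epsilon=0$\\
\hline
1&1&&11&1, 3, 5, 7, 9, 11&\\
2&2&0, 2&12&2, 4, 6, 8, 10&\\
3&1, 3&&13&3, 5, 7, 9&\\
4&2, 4&&14&4, 6, 8&2, 4, 6, 8\\
5&3, 5&&15&3, 5, 7&\\
6&4, 6&2, 4&16&2, 4, 6&\\
7&3, 5, 7&&17&1, 3, 5&\\
8&2, 4, 6, 8&&18&2, 4&0, 2\\
9&1, 3, 5, 7, 9&&19&1, 3&\\
10&2, 4, 6, 8, 10&0, 2, 4, 6, 8, 10&20&2&\\
\hline
\end{tabular}
\end{table}

Consider the cone of vectors of negative square in $\Lambda_+\otimes\R$, which has two components. It is cut into \emph{chambers} by the hyperplanes $v^\perp$, where
\begin{equation}\label{e:walls}
v\in\Lambda_+^*,\qquad 11v\in\Lambda_+,\qquad 0<v^2\le2.
\end{equation}
Let $\Or'(\Lambda_+)$ be the group of isometries acting trivially on the 11-part of $\Lambda_+^*/\Lambda_+$.

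\begin{theorem}\label{t:types}
\begin{enumerate}
\item[(i)] There are exactly 75 types. They are determined by the invariants $(r,a,\epsilon)$, which are listed in Table \ref{tab}.
\item[(ii)] The space of $\SL(10,\R)$-orbits of type $c$ is the quotient of
\[\Cc_c^\circ=\{x+iy\in\Cc^\circ\mid x\in\Lambda_+\otimes\R,\ y\in\Lambda_-\otimes\R\}\]
by the centralizer $\Gamma_c$ of $c$.
\item[(iii)] The connected components of the set of nonsingular real trivectors of type $c$ are in bijection with the $\Or'(\Lambda_+)$-orbits of chambers. The components modulo $\GL(10,\R)$ are in bijection with the $\Or(\Lambda_+)$-orbits of chambers.
\end{enumerate}
\end{theorem}

\section{A lattice of signature $(20,2)$}\label{s:lattice}

The cone $\Cc$ has two components, which are interchanged by $\Gamma$. An \emph{automorphic form of weight $k$} is a $\Gamma$-invariant holomorphic function on $\Cc$, homogeneous of degree $-k$. By \cite{BB} these forms span a finitely generated normal algebra $\mathcal A$, and $\Gamma\backslash\Cc$ is a Zariski open subset of $\Spec\mathcal A$. The variety $\Pp=\Gamma\backslash\Cc/\C^*$ is irreducible and quasi-projective of dimension 20, with finite quotient singularities.

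\subsection{An automorphic form}
The squares of the vectors of $\Lambda^*\setminus\Lambda$ are congruent modulo 2 to $2e/11$ with $e\in\{1,3,4,5,9\}$. Each value is taken on exactly two opposite classes of $\Lambda^*/\Lambda$. All squares lie in $\frac2{11}\Z$, so roots are primitive in $\Lambda^*$.

\begin{proposition}\label{p:F}
There is a holomorphic function $F$ on $\Cc$, homogeneous of degree $-32$, such that $F^2$ is $\Gamma$-invariant and the zero set of $F$ is $\Cc\setminus\Cc^\circ$. It vanishes to order one along the hyperplanes of the roots.
\end{proposition}

\begin{proof}
Realize $E_8$ as $D_8\cup(D_8+(\frac12,\dots,\frac12))$, and write its vectors as $(u;a,b,c)$ with $u\in\Q^5$. Embed $K$ as the span of $(0;1,-1,0)$ and $(0;2,1,-1)$. Its orthogonal complement $N$ consists of the vectors $(u;t,t,3t)$ of $E_8$. The roots of $N$ have $t=0$, so they are the 40 roots of $D_5$. Moreover, $\Lambda$ is the orthogonal complement of $N$ in the unimodular lattice $M=E_8^3\oplus U^2$.

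Let $F$ be the quasi-pullback to $\Lambda$ of Borcherds' form of weight 12 on $M$; see \cite[Theorem 1.2]{BKPS} and \cite[Section 8]{GHS}. It is a nonzero form of weight $12+40/2=32$ with the determinant character. Its divisor is the sum of the hyperplanes $\rho'^\perp$, taken over the pairs $\pm\rho$ of roots of $M$ whose projection $\rho'\in\Lambda^*$ has positive square. We define $F$ on the second component of $\Cc$ by means of an element of $\Gamma$.

Each such $\rho'$ is short or a root. A root of $\Lambda$ spans the same line as $\rho'$ only if it equals $\pm\rho$. It remains to show that every short vector is some $\rho'$.

The projection of $(u;a,b,c)$ to $N\otimes\Q$ has square $u^2+(a+b+3c)^2/11$. Let $u_1=(1,0,0,0,0)$. Then the roots
\[(u_1;0,0,1),\quad(0;1,0,1),\quad(\tfrac12,\dots,\tfrac12;-\tfrac12,-\tfrac12,\tfrac12),\quad(u_1;1,0,0),\quad(0;1,1,0)\]
have $\rho'^2=2e/11$ with $e=1,3,4,5,9$ respectively. If $v$ is short, then $v^2=\rho'^2$ and $v-\rho'\in\Lambda$ for one of these roots or its negative. Thus $\rho+(v-\rho')$ is a root of $M$ with projection $v$.
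\end{proof}

\subsection{Divisors}

\begin{proposition}\label{p:Cl}
The class group of $\Pp$ has rank at most 6. The divisor $F=0$ on $\Pp$ has at least 6 irreducible components, five of which come from short vectors.
\end{proposition}

\begin{proof}
For $\gamma\in\Lambda^*/\Lambda$ and $m>0$, let $H(m,\gamma)=H(m,-\gamma)$ be the Heegner divisor defined by the vectors $v\in\gamma$ with $v^2=2m$. Since $\Lambda$ contains $U^2$, these divisors span $\mathrm{Cl}(\Pp)\otimes\Q=\mathrm{Pic}(\Pp)\otimes\Q$ by \cite{BLMM}.

Let $\lambda$ be the Hodge class and $\ell$ a linear form on $\mathrm{Pic}(\Pp)\otimes\Q$. By \cite{Bo,Mc}, the series
\[-\ell(\lambda)\,\mathfrak e_0+\sum_{m,\gamma}\ell(H(m,\gamma))\,q^m\mathfrak e_\gamma\]
is a holomorphic vector-valued modular form of weight 11 for the Weil representation. Suppose that $\ell$ kills $\lambda$ and the five divisors with $m<1$. Dividing by the cusp form of weight 12 then gives a holomorphic form of weight $-1$, which must vanish. Hence $\ell=0$, and the rank is at most 6.

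Adding a primitive isotropic vector of a summand $U$ to the five vectors $\rho'$ above gives primitive vectors of $\Lambda^*$ with five different squares. Together with a root they define six inequivalent hyperplanes.
\end{proof}

\subsection{Involutions}

\begin{proposition}\label{p:inv}
The conjugacy classes of involutions $c\in\Gamma$ with both eigenlattices hyperbolic are determined by $(r,a,\epsilon)$, and the values that occur are those of Table \ref{tab}. The image of $\Gamma_c$ in $\Or(\Lambda_+)$ is $\Or'(\Lambda_+)$.
\end{proposition}

\begin{proof}
Write $q_L$ for the discriminant form of an even lattice $L$. The involution $c$ extends to the unimodular lattice $M$, acting trivially on $N$. Hence $\Lambda_-$ is 2-elementary, of signature $(r-1,1)$. By \cite[Theorems 3.6.2 and 3.6.3]{Ni} such a lattice is determined by $(r,a,\epsilon)$, and the map $\Or(\Lambda_-)\to\Or(q_{\Lambda_-})$ is surjective. It exists if and only if $a\le r$, $a\equiv r\pmod 2$, and the following conditions hold for $s=r-2$:
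\begin{itemize}
\item if $\epsilon=0$, then $4\mid s$; if in addition $a=r$, then $8\mid s$;
\item if $a=0$, then $\epsilon=0$ and $8\mid s$;
\item if $a=1$, then $s\equiv\pm1\pmod8$;
\item if $a=2$ and $s\equiv4\pmod8$, then $\epsilon=0$.
\end{itemize}

The lattice $\Lambda_+$ has signature $(21-r,1)$ and discriminant form $(-q_{\Lambda_-})\oplus q_\Lambda$. Conversely, gluing such a lattice to $\Lambda_-$ along the 2-parts gives an involution of the required kind on a lattice in the genus of $\Lambda$. That lattice is isomorphic to $\Lambda$ by \cite[Corollary 1.13.3]{Ni}.

We apply \cite[Theorem 1.10.1]{Ni} to decide when $\Lambda_+$ exists. We need $r\le21$ and $a\le22-r$, and the conditions above exclude $r=21$. One further condition arises, when $a=22-r$ and $\epsilon=0$; this means $(r,a)=(14,8)$ or $(18,4)$. It requires that $11\cdot2^a$ agree, up to sign and squares of units, with the determinant of the 2-adic lattice of rank $a$ with form $-q_{\Lambda_-}$. This determinant is $\pm3\cdot2^8$ in the first case and $\pm2^4$ in the second. Since $11\equiv3\pmod8$, only the first case occurs. This gives Table \ref{tab}.

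Next we show that $\Lambda_+$ is unique in its genus. Let $n=22-r$, so that $a\le n$. Suppose that $n\ge3$. By \cite[Chapter 15, Theorem 21]{CS}, a second class would force $k^{n(n-1)/2}$ to divide $4^{[n/2]}\cdot11\cdot2^a$ for some nonsquare $k\equiv0,1\pmod4$. Then $k$ would be a power of 2 with $k\ge8$, which is impossible. If $n=2$, then $a=2$ and $\Lambda_+$ is twice a binary form of determinant $-11$. The only such forms are $\pm(x^2-11y^2)$, and the 11-part of the discriminant form shows that $\Lambda_+=\langle-2\rangle\oplus\langle22\rangle$.

By the surjectivity of $\Or(\Lambda_-)\to\Or(q_{\Lambda_-})$, any isometry between the lattices $\Lambda_+$ of two involutions with the same invariants extends to $\Lambda$. Since $\Or(\Lambda)=\Gamma\times\{\pm1\}$, both assertions follow.
\end{proof}

\section{The periods of a trivector}\label{s:periods}

For $\sigma\in\T^\circ$, let $H_\sigma\subset H^{20}(X_\sigma,\Z)$ be the orthogonal complement of $H^{20}(\Gr,\Z)$. Besides Lefschetz theory \cite{Vo}, we use the following known results.
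\begin{enumerate}
\item[(K1)] The complement of $\T^\circ$ is an irreducible hypersurface $\Delta=0$, where $\Delta\in\mathcal R$ has degree 640 (\cite{Las}; see also \cite{BS}). For a general point $\sigma$ of this hypersurface, $X_\sigma$ has a single singular point, which is a node.
\item[(K2)] The lattice $H_\sigma$ is isometric to $\Lambda$. Its Hodge numbers are $h^{11,9}=h^{9,11}=1$ and $h^{10,10}=20$. Up to sign it is the primitive second cohomology of the Debarre--Voisin fourfold \cite{DV,BS}.
\item[(K3)] There is a dense open $\GL(V)$-stable subset of $\T^\circ$ in which two trivectors with Hodge isometric lattices $H_\sigma$ are $\GL(V)$-conjugate. This is the birationality theorem of \cite{OG}, combined with (K2) and the Torelli theorem for hyperk\"ahler manifolds \cite{Ma}.
\item[(K4)] A general trivector has trivial stabilizer in $G$ \cite{GL}.
\end{enumerate}

\subsection{Stabilizers}
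The use of the jet bundle in the next lemma is in the spirit of \cite{PS}.

\begin{lemma}\label{l:stab}
No nontrivial one-parameter subgroup $\C^*\to G$ fixes a mild trivector.
\end{lemma}

\begin{proof}
Let $J$ be the bundle of 1-jets of $\Oo(1)$, of rank 22. In the equivariant cohomology of the diagonal torus of $G$, consider
\[I=\int_{\Gr}c_{22}(J)\,c_1(\Oo(1)).\]
This is a symmetric quadratic form in the weights $w_1,\dots,w_{10}$ of $V$. Since $\sum w_i=0$, we have $I=\kappa\sum w_i^2$ for a constant $\kappa$.

At the coordinate point given by a 3-element set $A$, the bundle $\Oo(1)$ has weight $w_A=\sum_{i\in A}w_i$. The weights of $J$ are $w_A$ and the $w_{A'}$, where $A'$ runs over the 21 sets differing from $A$ in one element. The tangent weights are the differences $w_A-w_{A'}$, and their sum is $10w_A$.

We compute $\kappa$ by localization for $w=(1,1,1,0,0,0,0,-1,-1,-1)$. The fixed components are indexed by the numbers of weights $1,0,-1$ in $A$. Up to reversal of the index they are as follows, where $J_0\subset J$ is the subbundle of weight zero.
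\[\begin{array}{c|cccccc}
&(3,0,0)&(2,1,0)&(2,0,1)&(1,2,0)&(1,1,1)&(0,3,0)\\\hline
\text{dimension}&0&5&4&6&7&3\\
\text{rank of }J_0&0&6&8&8&8&4
\end{array}\]
A component contributes nothing when the rank of $J_0$ exceeds its dimension. Each of the two isolated points contributes $3^2\cdot2^{12}\cdot(1/2)^9=72$. Hence $\kappa=144/6=24$.

Now let a one-parameter subgroup with weights $w$ fix a mild $\sigma$. The 1-jet of $\sigma$ is an invariant section of $J$, and it vanishes only at the finitely many singular points $x$ of $X_\sigma$. So $c_{22}(J)$ is supported at these points, and $I$ is a linear combination of the weights $w_x$ of $\Oo(1)$ there. It suffices to show that every $w_x$ is zero, because then $\sum w_i^2=0$.

Suppose that $w_x\ne0$, and let $f$ be the equation of $X_\sigma$ in the standard chart at $x$. The action gives a vector field $\xi$ with $\xi f=f$ whose linear part has trace 10. The singularity is simple, so it also has an Euler field $E$ with $Ef=f$, of trace $10+1/h$, where $h$ is the Coxeter number. The partial derivatives of $f$ form a regular sequence and $(\xi-E)f=0$. Hence $\xi-E=\sum a_{ij}(\partial_jf)\partial_i$ with $a_{ij}=-a_{ji}$. The linear part of such a field has trace zero, a contradiction.
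\end{proof}

\begin{corollary}\label{c:proper}
Let $P\in\mathcal R$ be homogeneous, and suppose that all trivectors in $\T_P=\{P\ne0\}$ are mild. Then they have closed orbits and finite stabilizers, and $G$ acts properly on $\T_P$. This applies to $P=\Delta$.
\end{corollary}

\begin{proof}
The stabilizer of a closed orbit is reductive, so it is finite by the lemma. A nonclosed orbit would have a closed orbit of smaller dimension in its closure, which is impossible. Properness follows from \cite[Corollary 2.5]{MFK}.
\end{proof}

\subsection{The period vector}
The lattice $L=H^{20}(\Gr,\Z)$ is primitive in the unimodular lattice $H^{20}(X_\sigma,\Z)$. So $H_\sigma^*/H_\sigma$ is canonically isomorphic to $L^*/L$, which does not depend on $\sigma$. A \emph{marking} is an isometry $H_\sigma\to\Lambda$ inducing a fixed isomorphism of discriminant groups.

The marked nonsingular trivectors form a Galois covering $\Tt^\circ\to\T^\circ$ with group $\Gamma$. The groups $G$ and $\C^*$ act on it and commute with $\Gamma$. Complex conjugation $X_{\bar\sigma}\to X_\sigma$ preserves orientations and acts on $L$ as $(-1)^{10}=1$. Hence it lifts to an antiholomorphic involution of $\Tt^\circ$ commuting with $\Gamma$.

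Let $\Omega$ be a nonzero real section of the trivial bundle $K_{\Gr}\otimes\Oo(10)$. The residue of $\Omega/\sigma^{10}$ lies in the step $F^{11}$ of the Hodge filtration of $H_\sigma\otimes\C$, which is the line $H^{11,9}$. Its image under the marking is the \emph{period vector}. This defines a holomorphic map $\varpi\colon\Tt^\circ\to\Cc\cup\{0\}$. For $g\in G$, $t\in\C^*$ and $\gamma\in\Gamma$ it satisfies
\begin{equation}\label{e:equiv}
\varpi(gt\gamma\st)=t^{-10}\gamma\varpi(\st),\qquad\varpi(\overline{\st})=\overline{\varpi(\st)}.
\end{equation}
Put $f=\sigma/\sigma_1$ and $\omega=\Omega/\sigma_1^{10}$ for a second trivector $\sigma_1$. By Leray's residue formula, the period of $\sigma-t\sigma_1$ over a cycle $\beta(t)$ in the fibre $f=t$ is
\begin{equation}\label{e:leray}
\frac1{9!}\,\frac{d^9}{dt^9}\int_{\beta(t)}\frac\omega{df}.
\end{equation}

Let $B$ be a small ball around an arbitrary $\sigma\in\T$. Choose a connected component of the preimage of $B\cap\T^\circ$ in $\Tt^\circ$. Its stabilizer in $\Gamma$ is the \emph{local monodromy group} of $\sigma$. By the Picard--Lefschetz formula it is generated by the reflections in the vanishing cycles of the nodal trivectors in $B$, and these cycles are roots.

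Let $\T^f$ be the open set where this group is finite. For $\sigma\in\T^f$ the chosen component extends to a normal analytic space $\Bt$, finite over $B$, with a single point $\st$ over $\sigma$. These spaces glue to a space $\Tt^f$ with $\Gamma\backslash\Tt^f=\T^f$, and all the actions above extend to it.

Each component of $\Cc/\C^*$ is isomorphic to a bounded convex domain. By Riemann's extension theorem and the maximum principle, the line $H^{11,9}$ extends to a holomorphic map $\Bt\to\Cc/\C^*$. So we may write locally
\begin{equation}\label{e:u}
\varpi=u\,\varpi_0,
\end{equation}
where $\varpi_0\colon\Bt\to\Cc$ is holomorphic and $u$ is a holomorphic function over $B\cap\T^\circ$.

We need two differential forms. Let $\eta$ be the residue of $dz_1\wedge\dots\wedge dz_{22}/(z,z)$. It is a nowhere vanishing 21-form on $\Cc$, of weight 20 under scaling, and $\Gamma$-invariant up to sign. Let $\theta$ be the contraction of a constant volume form on $\T$ with the 99 vector fields given by a basis of $\mathfrak{sl}(V)$. It is a 21-form of weight 120, and it vanishes exactly where the stabilizer is infinite.

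The coefficients of $\theta$ have degree $99<640$, so they are not all divisible by $\Delta$. Let $\Sigma$ be the dense open part of the hypersurface $\Delta=0$ where it is smooth, $\theta\ne0$, and $X_\sigma$ has a single node and no other singular point.

\begin{lemma}\label{l:node}
Let $\sigma\in\Sigma$ have vanishing cycle $\delta$, so that $\Bt$ is the double cover $\tau^2=\Delta$. Then $\varpi$ extends holomorphically to $\Bt$, and $(\varpi,\delta)$ is $\tau$ times a unit.
\end{lemma}

\begin{proof}
A class orthogonal to $\delta$ is represented by a cycle avoiding a small ball around the node. Its period is an integral of $\Omega/\sigma^{10}$ over a fixed tube, so it is holomorphic on $B$.

By the Morse lemma with parameters, the equation near the node is $\sum_{i=1}^{21}x_i^2=t$, where $t$ is $\Delta$ times a unit. The integral of $\omega/df$ over the vanishing sphere is $t^{19/2}$ times a unit. Now apply \eqref{e:leray}.
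\end{proof}

\begin{proposition}\label{p:id}
The map $\varpi$ takes $\Tt^\circ$ to $\Cc^\circ$, and for nonzero constants $c_1,c_2$ we have
\[\varpi^*\eta=\pm c_1\Delta^{-1/2}\,\theta,\qquad F^2\circ\varpi=c_2\Delta.\]
Over a point of $\Sigma$ the extended map is a submersion to $\Cc'$, and its value $z$ satisfies $R_z=\{\pm\delta\}$.
\end{proposition}

\begin{proof}
By \eqref{e:u}, the form $\varpi^*\eta$ is holomorphic wherever $u$ is, and it vanishes where $u$ does. It is annihilated by contraction with the tangent vectors to the orbits. By Corollary \ref{c:proper} we therefore have $\varpi^*\eta=\phi\,\theta$ with $\phi$ holomorphic on $\Tt^\circ$.

The function $\phi^2$ descends to $\T^\circ$. By \eqref{e:equiv} it is homogeneous of degree
\[2(-10\cdot20-120)=-640.\]
It is not identically zero, because $\varpi\not\equiv0$ by Lemma \ref{l:node}, and the line $H^{11,9}$ depends on 20 parameters by (K3).

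Near a point of $\Sigma$ we have $\theta=d\Delta\wedge\theta'$, since $\Delta$ is invariant. So the pull-back of $\theta$ to $\Bt$ vanishes to order exactly one along $\tau=0$. By Lemma \ref{l:node} the function $u$ is holomorphic on $\Bt$, and hence $\phi^2\Delta$ is bounded. By the theorems of Riemann and Hartogs it extends to all of $\T$. It is homogeneous of degree zero, so it is a nonzero constant.

This proves the first identity. It follows that $\varpi^*\eta$ has no zeros over $\T^\circ\cup\Sigma$. Thus $u$ has no zeros there and $\varpi$ is a submersion to $\Cc$.

The function $F^2\circ\varpi$ now descends to $\T^\circ\cup\Sigma$ and extends to $\T$. It is a nonzero homogeneous polynomial of degree $10\cdot64=640$. It vanishes on $\Sigma$, where the period is orthogonal to $\delta$. This proves the second identity, and hence $\varpi(\Tt^\circ)\subset\Cc^\circ$. Finally, $F\circ\varpi$ is $\tau$ times a unit on $\Bt$. So $z$ lies on no hyperplane of the divisor of $F$ other than $\delta^\perp$.
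\end{proof}

\subsection{Finite local monodromy}

\begin{proposition}\label{p:ext}
The period vector extends to a holomorphic map $\Tt^f\to\Cc'$. If $z=\varpi(\st)$, then $R_z$ is the set of vanishing cycles of the trivectors in $B\cap\Sigma$, and the local monodromy group is $W_z$.
\end{proposition}

\begin{proof}
The function $u$ of \eqref{e:u} is a unit outside a subset of codimension 2 of the normal space $\Bt$. So it is a unit, and $\varpi$ extends to a map to $\Cc$.

Let $v$ be a short vector or a root orthogonal to $z$. The equation $(\varpi,v)=0$ defines a nonempty hypersurface in $\Bt$ lying over $\Delta=0$. It therefore contains a point over $\Sigma$. By Proposition \ref{p:id}, $\pm v$ is the vanishing cycle at that point. In particular $z\in\Cc'$.

Conversely, the reflections in the vanishing cycles fix $\st$, and so they fix $z$.
\end{proof}

\begin{lemma}\label{l:milnor}
Suppose that $X_\sigma$ has finitely many singular points. Then the images of their Milnor lattices in $\Lambda$ are generated by vanishing cycles of trivectors in $B\cap\Sigma$, and every such cycle lies in one of these images. If $\sigma$ is mild, then $\sigma\in\T^f$, and $R_z$ is the orthogonal union of the root systems of the singular points.
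\end{lemma}

\begin{proof}
For general $\sigma_1$ and general $\sigma'$ near $\sigma$, the function $\sigma'/\sigma_1$ is a Morsification of $\sigma/\sigma_1$ at each singular point. Its vanishing cycles generate the Milnor lattices. The node of any trivector in $B\cap\Sigma$ lies in one of the Milnor balls, and so does its vanishing cycle.

If $\sigma$ is mild, the Milnor lattices are mutually orthogonal definite root lattices. So they embed in $\Lambda$ and the local monodromy group is finite. The last assertion follows from Proposition \ref{p:ext}.
\end{proof}

\section{Classification of the orbits of $\SL(10,\R)$ on $\bigwedge^3\R^{10}$}\label{s:class}

We begin with the complex orbits, first nonsingular and then singular. The real orbits are treated in the last subsection.

\subsection{The nonsingular complex orbits}

\begin{lemma}\label{l:fibre}
Let $P$ be as in Corollary \ref{c:proper}. Then each nonempty fibre of $\varpi$ on the preimage of $\T_P$ is a single $G$-orbit, on which $G$ acts freely.
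\end{lemma}

\begin{proof}
Let $\st$ lie over $\T_P$ and have period $z$. By Proposition \ref{p:ext}, $\varpi$ induces a map $B\to\Cc/W_z$. By Chevalley's theorem the target is smooth near the image of $z$. Near $z$ the function $F$ is a unit times the product of the positive roots of $R_z$. Hence $F\eta$ descends to a nowhere vanishing form on $\Cc/W_z$ there.

By Proposition \ref{p:id}, the pull-back of this form to $B$ is a nonzero multiple of $\theta$, and $\theta(\sigma)\ne0$. So a slice $S$ through $\sigma$, transversal to the orbit, maps locally isomorphically to $\Cc/W_z$. In particular $\varpi$ is open at $\st$.

If $g\in G$ fixes $\st$, then $g$ has finite order and we may take $S$ to be $g$-stable. Then $g$ fixes $S$ pointwise. Since $G\cdot S$ is open, (K4) gives $g=1$.

Call $z$ \emph{general} if it is not an eigenvector of a nontrivial element of $\Gamma$, and is not the period of a trivector of $\T^f$ outside the open set of (K3). General vectors are dense in $\Cc$. Suppose that $\st_1,\st_2$ have the same general period $z$. By (K3) we have $\st_2=gt\gamma\st_1$, so that $z=t^{-10}\gamma z$. Hence $\gamma=1$ and $t^{10}=1$. Then $t$ acts as the scalar matrix $t^7\in G$, and $\st_2\in G\st_1$.

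Now let $\st_1,\st_2$ have the same arbitrary period. By openness they are limits of two sequences with equal general periods. These sequences are related by elements $g_n\in G$. By properness a subsequence of $(g_n)$ converges, and its limit takes $\st_1$ to $\st_2$.
\end{proof}

\begin{proposition}\label{p:surj}
We have $\varpi(\Tt^\circ)=\Cc^\circ$. The hyperplanes of the roots define a single irreducible divisor of $\Pp$.
\end{proposition}

\begin{proof}
Let $\mathcal M=\T^\circ/\GL(V)$. This is a normal affine variety of dimension 20. Its only units are the constants, because $\Delta$ is irreducible. The induced map $\mathcal M\to\Pp$ is algebraic by Borel's theorem \cite{Borel} and injective by Lemma \ref{l:fibre}. By Zariski's main theorem it is an open immersion.

Since $\mathcal M$ is affine, its complement in $\Pp$ is a union of prime divisors. A linear relation among their classes would give a nonconstant unit on $\mathcal M$. So there are at most six of them, by Proposition \ref{p:Cl}. The complement contains the divisor $F=0$, which has at least six components. Hence it equals this divisor, and exactly one component comes from roots. The image of $\varpi$ is stable under $\Gamma$ and $\C^*$, so it is $\Cc^\circ$.
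\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inv}]
Let $f\in\mathcal A'_k$. Then $f\circ\varpi$ is a holomorphic function on $\T^\circ\cup\Sigma$, by Proposition \ref{p:id}. It therefore extends to an invariant polynomial of degree $10k$.

Conversely, the degree of a homogeneous $P\in\mathcal R$ is a multiple $10k$ of 10, as one sees from the centre of $G$. By Lemma \ref{l:fibre} and Proposition \ref{p:surj}, $P$ defines a holomorphic function on $\Cc^\circ$. The function $P^{64}/\Delta^k$ is regular on $\mathcal M$, so $P$ is meromorphic on $\Cc$. It is bounded near the period of a point of $\Sigma$, since $\varpi$ is a submersion there. Hence it has no pole along the irreducible divisor of the roots, and it lies in $\mathcal A'_k$.
\end{proof}

\subsection{The singular complex orbits}
By Theorem \ref{t:inv} we may regard $\mathcal A$ as a subalgebra of $\mathcal R$. Let $\mathfrak a\subset\mathcal A$ be the homogeneous ideal of the complement of $\Gamma\backslash\Cc'$ in $\Spec\mathcal A$.

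\begin{proposition}\label{p:onto}
The set $\T^f$ is the union of the sets $\T_P$ for homogeneous $P\in\mathfrak a$. The map $\varpi\colon\Tt^f\to\Cc'$ is surjective.
\end{proposition}

\begin{proof}
Let $P\in\mathfrak a$ be homogeneous and nonzero. It vanishes on the hyperplanes of the short vectors, so $\mathcal R[1/P]=\mathcal A[1/P]$ by Theorem \ref{t:inv}. The quotient morphism of $\T_P$ is thus a surjection
\[\T_P\longrightarrow\Gamma\backslash\{z\in\Cc\mid P(z)\ne0\},\]
and it extends the period map. If $\sigma\in\T_P$ maps to the class of $z$, then by continuity its local monodromy group is conjugate to a subgroup of $\Gamma_z$. Hence $\T_P\subset\T^f$.

Every $z\in\Cc'$ satisfies $P(z)\ne0$ for some such $P$. This gives surjectivity. Together with Proposition \ref{p:ext} it also shows that the sets $\T_P$ cover $\T^f$.
\end{proof}

\begin{proposition}\label{p:isol}
If $\sigma\in\T^f$, then $X_\sigma$ has finitely many singular points.
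\end{proposition}

\begin{proof}
Let $\mathcal S\subset\T\times\Gr$ be the set of pairs $(\sigma,x)$ at which the 1-jet of $\sigma$ vanishes. It is a vector bundle over $\Gr$. The projection $\pi\colon\mathcal S\to\{\Delta=0\}$ is proper, and is an isomorphism over $\Sigma$.

The Hessian determinant of $\sigma$ at $x$ is a nonzero section of the pull-back to $\mathcal S$ of
\[K_{\Gr}^{2}\otimes\Oo(21)=\Oo(1).\]
On a fibre of $\mathcal S$ it is a polynomial of degree 21 in the component of $\sigma$ in $\C^3\otimes\bigwedge^2\C^7$, invariant under $\SL(3)\times\SL(7)$. Its irreducible factors are also invariant. The centres of the two groups force their degrees to be divisible by 3 and by 7. So the polynomial is irreducible, and its zeros form a prime divisor $Z\subset\mathcal S$ of class $\Oo(1)$.

We construct a second divisor from the periods. Fix $\sigma\in\T^f$, with $\Bt$ and $z$ as before. For $s\in\pi^{-1}(B\cap\Sigma)$, choose a point $\tilde s\in\Bt$ over $\pi(s)$, and let $\pm\delta\in R_z$ be its vanishing cycle. Put
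\[\psi(s)=\prod_{\alpha\in R_z,\ (\alpha,\delta)=\pm1}(\varpi(\tilde s),\alpha).\]
Any two choices of $\tilde s$ differ by an element of $W_z$, so $\psi$ is well defined. It is holomorphic and bounded, and it has no zeros by Proposition \ref{p:id}. Hence it extends holomorphically to the manifold $\pi^{-1}(B)$.

If we replace $\sigma$ by a nearby point with period $z'$, then $R_{z'}\subset R_z$ and the omitted factors are bounded away from zero. So $\psi$ changes by a unit. The divisors of the functions $\psi$ therefore glue to an effective divisor $D$ on $\pi^{-1}(\T^f)$, which is principal on each $\pi^{-1}(B)$.

We claim that $D$ is supported in $Z$. If $(\sigma,x)\notin Z$, then $x$ is a node. Its vanishing cycle $\delta$ is defined up to sign over all of $B\cap\T^\circ$. By Proposition \ref{p:ext} this gives $W_z\delta=\{\pm\delta\}$. Thus no $\alpha\in R_z$ has $(\alpha,\delta)=\pm1$, and $\psi=1$ near $(\sigma,x)$.

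Next we show that $D\ne0$. Take a primitive sublattice $A_2\subset E_8\subset\Lambda$ and a very general $z\in\Cc$ orthogonal to it. Then $z\in\Cc'$ and $R_z$ is of type $A_2$. By Proposition \ref{p:onto}, $z$ is the period of some $\sigma\in\T^f$. The function $\psi$ vanishes on the nonempty set $\pi^{-1}(\sigma)$.

The set $\T^f$ is Zariski open, so $Z$ remains irreducible over it. Hence $D=mZ$ with $m>0$. It follows that for every $\sigma\in\T^f$ the ample bundle $\Oo(m)$ is trivial on the projective variety $\pi^{-1}(\sigma)$. This variety is the singular locus of $X_\sigma$, which is therefore finite.
\end{proof}

\begin{proposition}\label{p:mild}
A trivector is mild if and only if its local monodromy group is finite.
\end{proposition}

\begin{proof}
One direction is Lemma \ref{l:milnor}. Let $\sigma\in\T^f$, and let $x$ be a singular point of $X_\sigma$, which is isolated by Proposition \ref{p:isol}. By Lemma \ref{l:milnor} and Proposition \ref{p:ext}, its Milnor lattice maps to the span of $R_z$, preserving the intersection form. So this form is positive semidefinite, and the periods over all cycles in the Milnor fibre tend to zero as we approach $\sigma$.

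By Arnold's classification of singularities with a semidefinite form \cite{AGV}, the point $x$ is simple, or parabolic of type $P_8$, $X_9$ or $J_{10}$. Suppose that it is parabolic, and take $\sigma_1$ general. In suitable coordinates $f=\sigma/\sigma_1$ is weighted homogeneous of degree 1, with weights adding up to 10. The class of $dx_1\wedge\dots\wedge dx_{21}/df$ in the cohomology of the Milnor fibre is nonzero \cite{AGV}, and $\omega$ does not vanish at $x$. Hence for some cycle $\beta(t)$ we have
\[\int_{\beta(t)}\omega/df=bt^9+\text{higher powers of }t,\qquad b\ne0.\]
By \eqref{e:leray} its period tends to $b$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:complex}]
By Propositions \ref{p:onto} and \ref{p:mild}, Corollary \ref{c:proper} and Lemma \ref{l:fibre} apply to every homogeneous $P\in\mathfrak a$. So the orbits of mild trivectors are closed, and the fibre of $\varpi\colon\Tt^f\to\Cc'$ over each point is a single free $G$-orbit. Dividing by $\Gamma$ gives the bijection.

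For $\gamma\in\Gamma_z$ there is a unique $g\in G$ with $g\gamma\st=\st$. The map $\gamma\mapsto g$ is a homomorphism onto the stabilizer of $\sigma$. Its kernel is $W_z$, by Proposition \ref{p:ext}. The assertion on the singular points is part of Lemma \ref{l:milnor}.
\end{proof}

\subsection{The real orbits}

\begin{proof}[Proof of Theorem \ref{t:real}]
Let $\sigma$ be real and mild, and let $\st$ lie over it, with period $z$. Then $\overline{\st}=c\st$ for some $c\in\Gamma$, unique modulo $W_z$. By \eqref{e:equiv} we have $cz=\bar z$, and conjugating again gives $c^2\in W_z$. The $\Gamma$-orbit of the pair $(z,cW_z)$ depends only on the real orbit of $\sigma$.

Conversely, take a pair $(z,cW_z)$ with $z\in\Cc'$, $cz=\bar z$ and $c^2\in W_z$. Choose $\st$ with period $z$. The points $\overline{\st}$ and $c\st$ have the same period, so $\overline{\st}=gc\st$ for a unique $g\in G$. Conjugating gives
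\[\st=\bar gg\,c^2\st=\bar gg\,\st.\]
Since the action is free, $\bar gg=1$, so $g$ is a cocycle.

Replacing $\st$ by $b\st$, with $b\in G$, replaces $g$ by $\bar bgb^{-1}$. Since $H^1(\R,\SL_{10})=1$, we can arrange that $g=1$. This determines $\st$ up to $\SL(10,\R)$, and the underlying trivector is then real. Thus real orbits correspond bijectively to $\Gamma$-orbits of pairs.

Finally, $R_{\bar z}=R_z$, so $c$ preserves $R_z$. For each basis $\Pi$ of $R_z$, the coset $cW_z$ contains a unique element preserving $\Pi$. Its square lies in $W_z$ and preserves $\Pi$, so it is trivial. Since $W_z$ is transitive on bases, the $\Gamma$-orbits of pairs correspond to the $\Gamma$-orbits of triples.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:types}]
The equation $cz=\bar z$ means that $z=x+iy$ with $x\in\Lambda_+\otimes\R$ and $y\in\Lambda_-\otimes\R$. Such a $z$ lies in $\Cc$ if and only if $x^2=y^2<0$. Solutions exist if and only if both eigenlattices are hyperbolic, and they then lie in no hyperplane. So $\Cc_c^\circ$ is nonempty for every such $c$, and (i) follows from Proposition \ref{p:inv}.

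Consider the manifold of points $\st\in\Tt^\circ$ with $\overline{\st}=c\st$. It is a Galois covering, with group $\Gamma_c$, of the set of nonsingular real trivectors of type $c$. By Proposition \ref{p:id} and the preceding proof, $\varpi$ maps it submersively onto $\Cc_c^\circ$, and the fibres are the $\SL(10,\R)$-orbits. This gives (ii). Since $\SL(10,\R)$ is connected, the components of type $c$ correspond to the $\Gamma_c$-orbits of components of $\Cc_c^\circ$.

A short vector or a root $v$ excludes the points with $(x,v)=(y,v)=0$. This set has codimension at least 2 unless $cv=\pm v$. If $cv=-v$, then $2v=v-cv\in\Lambda$. Also $11v\in\Lambda$, so $v$ is a root of $\Lambda_-$. The vectors with $cv=v$ are exactly those of \eqref{e:walls}. Hence a component of $\Cc_c^\circ$ is a pair consisting of a chamber for $\Lambda_+$ and a Weyl chamber for $\Lambda_-$.

The element $c$ and the reflections in the roots of $\Lambda_-$ lie in $\Gamma_c$ and act trivially on $\Lambda_+$. Together they permute the Weyl chambers for $\Lambda_-$ transitively. The first assertion of (iii) now follows from Proposition \ref{p:inv}.

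A real matrix of determinant $-1$ has the form $\zeta g$ with $g\in G$ and $\zeta^{10}=-1$. It multiplies the period by $\zeta^{-30}=-1$. Since $\Or(\Lambda_+)=\Or'(\Lambda_+)\times\{\pm1\}$, the second assertion follows.
\end{proof}

\begin{example}\label{ex}
Consider the type $(20,2,1)$, for which $\Lambda_+=\langle-2\rangle\oplus\langle22\rangle$. The vectors $v\in\Lambda_+^*$ with $11v\in\Lambda_+$ form the ring $\Z[\sqrt{11}]$ with the quadratic form $\frac2{11}vv'$, where $v'$ is the conjugate of $v$. The fundamental unit is $u_0=10+3\sqrt{11}$, of norm 1.

The walls come from the elements with $1\le vv'\le11$. Norms are squares modulo 11, the prime 3 is inert, and there is no unit of norm $-1$. So up to units and rational multiples these elements are $1$ and $4\pm\sqrt{11}$.

On each half of the negative cone we use the coordinate $t=\log|x/x'|$. Put
\[T=\log\frac{u_0}{u_0'}\approx5.99,\qquad t_0=\log\frac{4+\sqrt{11}}{4-\sqrt{11}}\approx2.37.\]
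The walls are at $t\equiv0,\pm t_0\pmod T$. The group $\Or(\Lambda_+)$ is generated by $-1$, by $u_0$ and by conjugation. It has two orbits of chambers, represented by the intervals $(0,t_0)$ and $(t_0,T-t_0)$.

The first chamber has trivial stabilizer. The stabilizer of the second is generated by $x\mapsto-u_0x'$. This element lies in $\Or'(\Lambda_+)$, because $u_0\equiv-1\pmod{\sqrt{11}}$. So each of the two orbits splits into two $\Or'(\Lambda_+)$-orbits. We conclude that the nonsingular real trivectors of this type form four connected components, which a change of orientation interchanges in pairs.
\end{example}

\end{document}
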